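# On the Crane-Yetter Invariant of an Arbitrary Premodular Category

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a modular category, the Crane-Yetter invariant is a function of the signature and Euler characteristic. We remove the modularity hypothesis. For every premodular category the invariant is, up to an Euler factor, that of a finite gauge theory twisted by a finite-order character of a twisted spin bordism group. Conversely, every such gauge theory invariant comes from a unitary premodular category. This determines exactly which closed 4-manifolds the Crane-Yetter invariants distinguish. For finite fundamental groups they detect precisely the Euler characteristic and the stable diffeomorphism type. In particular they are not homotopy invariants. We also disprove a factorization conjecture of Bärenz and Barrett.

## 1. Introduction

State sums turn algebraic data into invariants of manifolds, and one would like to know how much topology they retain. In dimension four the basic example is the Crane-Yetter invariant $Z_{CY}$ of a premodular category $\mathcal A$ [CY], [CKY]. When $\mathcal A$ is modular, of dimension $\mathcal D$ and normalized Gauss sum $\kappa$, one has [Ro], [Th]

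$$Z_{CY}(W)=\mathcal D^{\chi(W)/2}\kappa^{\sigma(W)}.\tag{1.1}$$

Tham [Th] identifies the extended Crane-Yetter theory with skein theory and extends (1.1) to manifolds with boundary and corners. In [Th, §9.1] he asks what happens when $\mathcal A$ is not modular.

Several partial answers are known. Bärenz and Barrett [BB, Conjecture 8.1] conjectured that the invariant of a modularizable category is the product of the invariants of its Müger center and its modularization. Brewis [Br] proved this for cyclic pointed categories and their orthogonal sums, and evaluated the non-modularizable cyclic case. Reutter [Re] showed that $Z_{CY}$ is invariant under stable diffeomorphism and evaluated it on simply connected manifolds. He also showed that it is a homotopy invariant when $\mathcal A$ has no transparent fermion. Reutter and Schommer-Pries [RS] showed that finite gauge theories detect stable diffeomorphism for finite fundamental groups, but their theories are not constructed from premodular categories.

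A gauge-theoretic answer is expected from the classification of topological orders [JF] and from the physics of anomalies. State sums and handle formulas for anomalies appear in [BuB], [YZ] for bosons and in [TKBB], [DYY] for fermions. In [DYY], bordism invariance of the fermionic formula is stated as a conjecture.

### 1.1. Main results

A *pair* $\mathbf G=(G,t)$ is a finite group with a central element $t$ such that $t^2=1$. A $\mathbf G$-structure on a manifold is a lift of its structure group to $(\mathrm{Spin}\times G)/\langle(-1,t)\rangle$. For a character $\beta$ of the corresponding bordism group $\Omega_4^{\mathbf G}$, put

$$Z_{\mathbf G,\beta}(W)=\sum_{[\varphi]}\frac{\beta(W,\varphi)}{|\mathrm{Aut}\,\varphi|},$$

where the sum is over isomorphism classes of $\mathbf G$-structures on $W$. The Müger center of a premodular category determines a pair (§2.1).

**Theorem A.** *Let $\mathcal A$ be any premodular category, with dimension $\mathcal D$ and pair $\mathbf G$. There is a character $\beta$ of $\Omega_4^{\mathbf G}$, of finite order, such that for every closed oriented 4-manifold $W$,*

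$$Z_{CY}(W)=(\mathcal D|G|)^{\chi(W)/2}\,Z_{\mathbf G,\beta}(W).$$

Theorem 3.7 gives the version for manifolds with boundary.

**Theorem B.** *For every pair $\mathbf G$ and every finite-order character $\beta$ of $\Omega_4^{\mathbf G}$, there are a unitary premodular category and a number $\lambda>0$ such that $Z_{CY}(W)=\lambda^{\chi(W)}Z_{\mathbf G,\beta}(W)$ for all closed $W$.*

Together these classify the Crane-Yetter invariants of closed manifolds up to Euler factors. In Section 7 we deduce the following.

- Two closed connected 4-manifolds have the same Crane-Yetter invariants if and only if they have the same Euler characteristic and the same profinite bordism class (Theorem 7.1).
- For finite fundamental groups, this holds if and only if they have the same Euler characteristic and are stably diffeomorphic.
- Crane-Yetter invariants are not homotopy invariants (Corollary 7.2).
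- The conjecture of Bärenz and Barrett is false (Corollary 7.3).

Theorem B is an equality of closed invariants. We do not claim an equivalence of extended TQFTs, and the category is not produced by explicit formulas.

## 2. Background

Manifolds are smooth, compact and oriented, and $-W$ is $W$ with the opposite orientation. Categories are over $\mathbb C$.

### 2.1. Categories

A premodular category $\mathcal A$ is a ribbon fusion category. Write $X_i$ for its simple objects and $d_i$ for their dimensions. The number $\mathcal D=\dim\mathcal A=\sum d_i^2$ is a positive real. The *regular coloring* is $\Omega=\Omega_{\mathcal A}=\sum d_iX_i$, and it satisfies $X\cdot\Omega=\dim(X)\,\Omega$ in the Grothendieck ring. We write $\mathrm{ev}$ for the Reshetikhin-Turaev evaluation of graphs in $S^3$, and $\Omega L$ for a framed link $L$ with every component colored by $\Omega$.

Let $\mathcal B'$ denote the centralizer of a fusion subcategory $\mathcal B\subset\mathcal A$. We use the following fact [Mü2, Lemma 2.13].

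> **Killing lemma.** A meridian colored by $\Omega_{\mathcal B}$ acts on a strand colored by a simple $X$ as $\dim\mathcal B$ if $X\in\mathcal B'$, and as $0$ otherwise.

The Müger center is $\mathcal E=\mathcal A'$, and its objects are called *transparent*. By [De2], $\mathcal E$ is the category of representations of a finite group $G$ on super vector spaces, with a fixed central element $z$ acting as parity. The twist is a tensor automorphism of $\mathrm{id}_{\mathcal E}$, so it is given by a central element $t$. The ribbon condition gives $t^2=1$. We call $(G,t)$ the *pair of* $\mathcal A$. Note that $\dim V=\mathrm{tr}_V(zt)$ and $\dim\mathcal E=|G|$.

### 2.2. Skeins and handles

Let $\mathrm{Sk}(M)$ be the $\mathcal A$-skein module of a closed 3-manifold $M$. By [Th, §5], it is the Crane-Yetter state space of $M$. The maps induced by cobordisms can be computed handle by handle and do not depend on the handle decomposition. We regard $Z_{CY}(W)$ as a functional on $\mathrm{Sk}(\partial W)$. This is the mirror image of the convention in [Th], and the two differ by reversing the braiding.

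Let $W$ be connected, with one 0-handle and $n_k$ handles of index $k$. Let $N$ be the union of the 0- and 1-handles, let $M=\partial N=\#^{n_1}S^1\times S^2$, and let $L\subset M$ be the attaching link of the 2-handles. The cobordism $W\setminus N$ sends $y\in\mathrm{Sk}(\partial W)$ to a skein $x\in\mathrm{Sk}(M)$, and as in [Th, §9.1],

$$x=\mathcal D^{\,n_4-n_3}\,(y\cup\Omega L),\qquad Z_{CY}(W)(y)=\langle x\rangle.\tag{2.1}$$

Here $\langle\,\cdot\,\rangle$ is computed by drawing the 1-handles as dotted circles. One projects the strands through each dotted circle onto their unit-isotypic summand and applies $\mathrm{ev}$.

### 2.3. Finite gauge theories

Let $\mathrm{Fr}(X)$ be the oriented frame bundle of the stable tangent bundle of $X$. A $\mathbf G$-structure is the same as a principal $G$-bundle on $\mathrm{Fr}(X)$ with monodromy $t$ around the generator of $\pi_1SO$ in each fiber.

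For connected $X$, put $\pi^+(X)=\pi_1\mathrm{Fr}(X)$, and let $t_X$ be the image of that generator. Let $\mathrm{Hom}(X,\mathbf G)$ be the set of homomorphisms $\pi^+(X)\to G$ sending $t_X$ to $t$. Its conjugacy classes are the isomorphism classes of $\mathbf G$-structures. Over any finite groupoid we write $\int_\varphi F=\sum_{[\varphi]}F(\varphi)/|\mathrm{Aut}\,\varphi|$. For structures on a connected $X$,

$$\int_\varphi F=\frac1{|G|}\sum_{\varphi\in\mathrm{Hom}(X,\mathbf G)}F(\varphi).$$

A spin structure induces a $\mathbf G$-structure, and identifies all $\mathbf G$-structures with flat $G$-bundles. If $G=Q\times\mathbb Z/2$ and $t$ generates the second factor, then a $\mathbf G$-structure is a spin structure together with a $Q$-bundle.

The group $\Omega_4^{\mathbf G}$ is finitely generated and rationally isomorphic to $\Omega_4^{SO}$. So a character $\beta$ has finite order if and only if $\beta(K3)$ is a root of unity.

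## 3. The Crane-Yetter Invariant as a Gauge Theory

In this section we prove Theorem A. We split (2.1) into contributions of individual $\mathbf G$-structures and show that each is unchanged by surgery. Throughout, $\lambda=(\mathcal D|G|)^{1/2}$.

### 3.1. Holonomy of transparent graphs

Let $\mathcal V$ be the ribbon category of super vector spaces equipped with an even involution, which serves as the twist. Remembering only the actions of $z$ and $t$ gives a ribbon functor $\mathcal E\to\mathcal V$. The elements of $G$ act by monoidal automorphisms of this functor.

**Definition 3.1.** Let $\Gamma$ be a transparent (that is, $\mathcal E$-colored) ribbon graph in a 3-manifold with a $\mathbf G$-structure $\psi$. Embed a regular neighborhood of $\Gamma$ in $S^3$, preserving orientation. The spin structure of $S^3$ turns $\psi$ into a flat $G$-bundle on this neighborhood. Trivialize the bundle over the coupons, insert its parallel transport on each edge, and evaluate in $\mathcal V$. The result is $\mathrm{hol}_\Gamma(\psi)$.

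**Lemma 3.2.** *The number $\mathrm{hol}_\Gamma(\psi)$ is well defined and multiplicative under disjoint unions of graphs. If $K$ is a framed knot, then $\mathrm{hol}_{\Omega_{\mathcal E}K}(\psi)$ is $|G|$ when $\psi$ extends over a 2-handle attached along $K$, and $0$ otherwise.*

*Proof.* The trivializations do not matter because the coupons are $G$-equivariant. Two embeddings differ by crossing changes and full twists of edges. A crossing change has no effect. A full twist inserts $t$ in the evaluation and also multiplies the parallel transport by $t$, so it has no effect either. Multiplicativity follows by embedding the two graphs in disjoint balls.

Embed $K$ as a 0-framed unknot, and let $g$ be the resulting holonomy. Then $\psi$ extends over the handle exactly when $g=1$. The element $zt$ acts by a sign on each irreducible $V$, so

$$\sum_V\mathrm{tr}_V(zt)\,\mathrm{tr}_V(ztg)=\sum_V\mathrm{tr}_V(1)\,\mathrm{tr}_V(g)=|G|\,\delta_{g,1}.\qquad\square$$

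A transparent strand can be passed through any other strand. Hence superimposing a transparent graph $\Gamma$ is a well-defined operator $x\mapsto x\cup\Gamma$ on $\mathrm{Sk}(M)$.

**Lemma 3.3.** *Let $M=\#^nS^1\times S^2$. Every $x\in\mathrm{Sk}(M)$ is a linear combination $\sum c_j\Gamma_j$ of transparent graphs. The function $\hat x=\sum c_j\mathrm{hol}_{\Gamma_j}$ depends only on $x$, and*

$$\langle x\rangle=|G|^{-n}\sum_{\psi\in\mathrm{Hom}(M,\mathbf G)}\hat x(\psi).\tag{3.1}$$

*Proof.* Fuse the strands crossing each of the $n$ spheres into one simple strand. A regularly colored meridian of this strand can be pulled around the sphere to a split unknot, which has value $\mathcal D$. By the killing lemma, the term vanishes unless the strand is transparent. The rest of the graph can be moved into a ball and replaced by a single coupon. This coupon is a morphism of $\mathcal E$, since $\mathcal E$ is a full subcategory. This proves the first claim.

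In the dotted circle picture $\mathrm{Hom}(M,\mathbf G)=G^n$. The value $\mathrm{hol}_\Gamma(g_1,\dots,g_n)$ is obtained by inserting $g_i$ on the strands through the $i$-th circle. Averaging over $g_i$ projects onto the unit-isotypic summand. Thus (3.1) holds for transparent graphs.

It follows that for every transparent $\Gamma'$, the average of $\hat x\cdot\mathrm{hol}_{\Gamma'}$ is $\langle x\cup\Gamma'\rangle$, which depends only on $x$. Take for $\Gamma'$ a single coupon $f\in\mathrm{End}_G(V_1\otimes\dots\otimes V_n)$, with $V_i$ closed up through the $i$-th circle. Its holonomy is $\mathrm{tr}(f\circ(ztg_1\otimes\dots\otimes ztg_n))$. By Peter-Weyl, these functions span the conjugation-invariant functions on $G^n$. Hence $x$ determines $\hat x$. $\square$

### 3.2. Bordism invariance

**Definition 3.4.** Let $W$ be connected, let $\varphi$ be a $\mathbf G$-structure on $W$, and let $y\in\mathrm{Sk}(\partial W)$. With $x$ as in (2.1), put

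$$b(W,\varphi;y)=|G|^{1-n_1}\,\lambda^{-\chi(W)}\,\hat x(\varphi|_M).$$

We omit $y$ when $W$ is closed.

**Lemma 3.5.** *This number is independent of the handle decomposition, and*

$$Z_{CY}(W)(y)=\lambda^{\chi(W)}\int_\varphi b(W,\varphi;y).\tag{3.2}$$

*Proof.* Two decompositions with a single 0-handle are related by isotopies, slides, and births and deaths of canceling pairs, with no new 0-handles [GS, §4.2]. The skein $x$ depends only on $y$ and the submanifold $N\subset W$. Every move other than the birth or death of a 1-2 pair changes $N$ only by an isotopy.

Such a birth adds a summand $S^1\times S^2$ to $M$, and adds to $x$ the knot $\Omega K$ with $K=S^1\times\mathrm{pt}$. As in Lemma 3.3, we may replace $\Omega$ by $\Omega_{\mathcal E}$ on $K$. By Lemma 3.2, $\hat x(\varphi|_M)$ is multiplied by $|G|$. Since $n_1$ increases by one, $b$ is unchanged.

Now let $K'$ be a framed parallel of a component of $L$. From $\Omega_{\mathcal E}\cdot\Omega=|G|\,\Omega$ we get $x\cup\Omega_{\mathcal E}K'=|G|\,x$. By Lemma 3.2, $\hat x(\psi)=0$ unless $\psi$ extends over the corresponding 2-handle. The $\psi$ that extend over all 2-handles are exactly the elements of $\mathrm{Hom}(W,\mathbf G)$. So (3.2) follows from (3.1). $\square$

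**Lemma 3.6.**

1. *We have $b(S^4,\varphi)=b(S^1\times S^3,\varphi)=1$ for all $\varphi$.*
2. *If $Y$ is closed and connected, then $b(W\#Y,\varphi\#\psi;y)=b(W,\varphi;y)\,b(Y,\psi)$.*
3. *Suppose $(W',\varphi')$ is obtained from $(W,\varphi)$ by surgery on an interior circle, with the structures agreeing away from the surgery. Then $b(W',\varphi';y)=b(W,\varphi;y)$.*

*Proof.* (1) For $S^4$ we have $x=\mathcal D\cdot\emptyset$, so $b=|G|\lambda^{-2}\mathcal D=1$. For $S^1\times S^3$ we have $x=\emptyset$, $n_1=1$ and $\chi=0$.

(2) Merge the two 0-handles and discard one 4-handle of $Y$. The resulting skein is $\mathcal D^{-1}x_W\cup x_Y$, and holonomy is multiplicative. The remaining factor is $|G|^{-1}\lambda^2\mathcal D^{-1}=1$.

(3) Create a 1-2 pair and slide the new 1-handle until its core represents the surgery circle. Homotopic circles in a 4-manifold are isotopic. So we may assume $N=N_0\natural(S^1\times B^3)$, with the surgery performed on the second summand.

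Surgery replaces $N$ by $N_0\natural(S^2\times B^2)$, which is $N_0$ with a 2-handle attached along a 0-framed unknot $U$. It leaves $W\setminus N$ unchanged. Thus the skein of $W'$ in $\partial N_0$ is $x'=x\cup\Omega U$.

Write $x$ in terms of transparent graphs. Then $U$ can be unlinked from them and contributes $\mathcal D$. The structures $\varphi$ and $\varphi'$ agree near these graphs, so $\hat x'(\varphi')=\mathcal D\,\hat x(\varphi)$. Finally, $n_1$ drops by one and $\chi$ grows by two. Hence $b$ is multiplied by $|G|\lambda^{-2}\mathcal D=1$. $\square$

**Theorem 3.7.** *There is a character $\beta:\Omega_4^{\mathbf G}\to\mathbb C^\times$ such that $b(W,\varphi)=\beta(W,\varphi)$ for closed connected $W$. More generally, let $(W,\varphi)$ and $(W',\varphi')$ be connected, with their boundaries identified as $\mathbf G$-manifolds. Then*

$$b(W,\varphi;y)=\beta(W\cup-W')\;b(W',\varphi';y).$$

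*Proof.* Suppose two connected $\mathbf G$-manifolds are bordant relative to their boundary. Choose a connected bordism, and decompose it into handles of index $1,\dots,4$. All intermediate levels are then connected.

A 1-handle takes a connected sum with $S^1\times S^3$, and a 2-handle performs a surgery on a circle. Handles of index 3 and 4 reverse these operations. By Lemma 3.6, $b$ takes the same value on both ends.

So $b$ defines a function $\beta$ on $\Omega_4^{\mathbf G}$. It is multiplicative and $\beta(0)=1$, so it is a character. For the last claim, $W$ is bordant relative to its boundary to $W'\#Y$, where $Y$ is a connected representative of $[W\cup-W']$. Apply Lemma 3.6(2). $\square$

When $\mathcal A$ is modular, $G$ is trivial and $\beta=\kappa^\sigma$. Then $\kappa^{-\sigma(W)}b(W;y)$ is the Reshetikhin-Turaev invariant of $(\partial W,y)$, and we recover the formula of [Th, §9.1].

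**Corollary 3.8.** *For a closed 3-manifold $M$, the dimension of $\mathrm{Sk}(M)$ is the number of classes of $\mathbf G$-structures $\psi$ on $M$ such that $\beta$ is trivial on the mapping torus of every $g\in\mathrm{Aut}\,\psi$. Here the circle carries its bounding spin structure.*

*Proof.* The dimension is $Z_{CY}(M\times S^1)$. Structures on $M\times S^1$ are pairs $(\psi,g)$. The pair of pants shows that $g\mapsto\beta(M\times S^1,\psi,g)$ is a character of $\mathrm{Aut}\,\psi$. Average over $g$. $\square$

### 3.3. The order of $\beta$

The next proof adapts the determinant argument used in [Va] for central charges.

**Proposition 3.9.** *The character $\beta$ has finite order.*

*Proof.* We show that $\xi=\beta(K3)$ is a root of unity. Call a link $L\subset S^3$ *even* if all its framings are even. Then $W_L=B^4\cup(\text{2-handles})$ is spin and has exactly one $\mathbf G$-structure. By (3.2),

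$$J(L):=\lambda^{-|L|}\,\mathrm{ev}(\Omega L)=\lambda|G|^{-1}b(W_L;\emptyset).$$

The group $\Omega_4^{\mathrm{Spin}}$ is generated by $K3$, which has signature $-16$. So if $\partial W_L$ and $\partial W_{L'}$ are spin diffeomorphic, Theorem 3.7 gives

$$J(L)=\xi^{(\sigma(W_{L'})-\sigma(W_L))/16}J(L').\tag{3.3}$$

Choose a surface bundle $E$ over a closed surface, with connected fiber $\Sigma$ and $\sigma(E)\ne0$ [At]. Choose a Heegaard splitting $S^3=B_-\cup(\Sigma\times I)\cup B_+$. After passing to a finite cover of the base, the monodromy of $E$ preserves the induced spin structure on $\Sigma$. It is given by a relation $\prod[a_i,b_i]=1$ in the mapping class group.

Let $V$ be the span of the even links in $B_-$, modulo the kernel of the pairing $J(L_-\cup L_+)$ with even links in $B_+$. The pairing factors through the skein module of $B_-$, so $V$ is finite-dimensional. It is nonzero because $J(\emptyset)=1$. An even link $C\subset\Sigma\times I$ acts on $V$ by stacking. Call this operator $P(C)$.

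Let $X(C)$ be the trace of the surgery on $C$. Suppose the surgery gives back the identity cylinder. The spin structure on the surgered 3-manifold is then unchanged, since it is determined by its restrictions to the two sides of $\Sigma$. By (3.3) and Novikov additivity,

$$P(C)=\xi^{-\sigma(X(C))/16}\,\mathrm{id}.\tag{3.4}$$

Since $\Omega_3^{\mathrm{Spin}}=0$, the mapping cylinder of any spin-preserving class $h$ is the surgery on some even link $C_h$. Its reflection $\overline C_h$ gives $h^{-1}$, and $X(\overline C_h)=-X(C_h)$. The trace of a stack of such links is the union of their traces with a $\Sigma$-bundle over a planar surface, glued along mapping tori.

For the stack $C_h\overline C_h$, this bundle caps off to the product of a mapping torus with an interval. The total signature is therefore zero, and $P(\overline C_h)=P(C_h)^{-1}$.

Now let $C$ be the stack of all the $C_{a_i}C_{b_i}\overline C_{a_i}\overline C_{b_i}$. The signatures of the individual traces cancel, and the planar bundle closes up to $\pm E$. So $\sigma(X(C))=\pm\sigma(E)\neq0$. But $P(C)$ is a product of commutators. Taking determinants in (3.4) gives $\xi^{\sigma(E)\dim V/16}=1$. $\square$

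Lemma 3.5, Theorem 3.7 and Proposition 3.9 prove Theorem A.

## 4. Subcategories from Link Invariants

In this section we show how to recognize a fusion subcategory of a modular category from a numerical invariant of links. The first step combines the universal construction of [BHMV] with Tannakian duality. The same combination is used in [MW] to show that unitary field theories are determined by their partition functions. The second step follows the idea of biprojections in subfactor theory [Bi].

Let $\mathcal C$ be a unitary modular category, and put $d=(\dim\mathcal C)^{1/2}$. Call $\mathcal C$ *anomaly-free* if both Gauss sums equal $d$. Write $M_L$ for the result of surgery on $L$. In the anomaly-free case,

$$\tau_{\mathcal C}(S^3_L;\Gamma)=d^{-|L|-1}\,\mathrm{ev}(\Omega L\cup\Gamma)$$

is the partition function of a unitary TQFT on oriented cobordisms [Tu, Chapter IV]. Its space on the torus is $K_0(\mathcal C)\otimes\mathbb C$. An object corresponds to the solid torus whose core it colors.

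**Definition 4.1.** A *link function* is a diffeomorphism invariant $f(M,L)$ of closed 3-manifolds with framed unoriented links. We require it to be multiplicative under disjoint union, with $f(\emptyset)=1$.

It is *positive* if, for every disjoint union of tori $\Sigma$, the kernel $f(U\cup_\Sigma-U')$ is positive semidefinite of finite rank. Here $U,U'$ range over 3-manifolds with boundary $\Sigma$ and with links in their interiors.

**Lemma 4.2.** *Let $f(M,L)=r^{|L|}\int_{a\in\mathfrak F(M,L)}w(a)$, where $r>0$, $\mathfrak F$ is a finite groupoid of fields, and $w$ takes values in $U(1)$. Assume the following.*

1. *Fields glue: $\mathfrak F(U\cup-U')$ is the homotopy fiber product of $\mathfrak F(U)$ and $\mathfrak F(U')$ over a finite groupoid $\mathfrak F(\Sigma)$.*
2. *For fields with identified restrictions to $\Sigma$, we have $w(a\cup-a')\,w(a'\cup-a'')=w(a\cup-a'')$.*

*Then $f$ is positive.*

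*Proof.* For each class $e$ in $\mathfrak F(\Sigma)$ that extends over some $U$, fix an extension $a_e$. Put $m_e(U)=r^{|L|}\int_aw(a\cup-a_e)$, integrating over the homotopy fiber of $\mathfrak F(U)$ at $e$. Then

$$f(U\cup-U')=\sum_{[e]}|\mathrm{Aut}\,e|^{-1}\,m_e(U)\overline{m_e(U')}.\qquad\square$$

Condition (2) holds whenever $w$ is a bordism character. Indeed, $(a\cup-a')\sqcup(a'\cup-a'')$ is bordant to $a\cup-a''$.

**Proposition 4.3.** *Let $\mathcal C$ be an anomaly-free unitary modular category. Let $f$ be a positive link function with $f(M,\emptyset)=\tau_{\mathcal C}(M)$. Assume the following for all $M$ and $L$, all framed knots $K\subset M\setminus L$, and a framed parallel $K'$ of $K$.*

- *(a) $f(M,L\cup K\cup K')=f(M,L\cup K)$.*
- *(b) $f(M_{K\cup K'},L\cup m\cup m')=c\,f(M_K,L\cup m)$ for a constant $c>0$, where $m,m'$ are 0-framed meridians of $K,K'$.*
- *(c) The number $\delta=f(S^1\times S^2,S^1\times\mathrm{pt})$ is nonzero.*

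*Then there is a fusion subcategory $\mathcal B\subset\mathcal C$ of dimension $1/\delta$ such that*

$$f(M,L)=(\dim\mathcal B)^{-|L|}\,\tau_{\mathcal C}(M;\Omega_{\mathcal B}L).$$

*If $f$ does not depend on framings, then the twist of $\mathcal B$ is trivial.*

*Proof.* Consider the category whose objects are disjoint unions of tori. Its morphisms are linear combinations of cobordisms containing links, modulo the null vectors of $f$. By Cauchy-Schwarz the null vectors form the radical of the pairing, so they form a tensor ideal. Complete this category under direct sums and idempotents, and call the result $\mathcal U$.

The category $\mathcal U$ is rigid symmetric, with $\mathrm{End}(\mathbf 1)=\mathbb C$ and finite-dimensional morphism spaces. Reversing cobordisms gives an involution with $\mathrm{tr}(g^*g)>0$ for $g\ne0$. So the endomorphism algebras are finite-dimensional $C^*$-algebras. Hence $\mathcal U$ is semisimple and its nonzero objects have positive dimension. Since $\dim\Lambda^nX=\binom{\dim X}{n}\geq0$ for all $n$, all dimensions are integers.

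A tensor category in characteristic zero whose dimensions are nonnegative integers is Tannakian [De1, Theorem 7.1]. As $\mathcal U$ is generated by one object, it has a fiber functor $\Phi$ over $\mathbb C$ [De1, Corollary 6.20].

Let $\mathcal U_0$ be the same category built without links. It maps to $\mathcal U$, so $\Phi$ restricts to a fiber functor on $\mathcal U_0$. The TQFT $\tau_{\mathcal C}$ is another one. Indeed, it kills null vectors, because $\|\tau_{\mathcal C}(y)\|^2=f(y\cup-y)$.

The isomorphisms between two fiber functors on $\mathcal U_0$ form a torsor under an affine algebraic group [DM, Theorem 3.2]. Such a torsor has a complex point. So we may identify $\Phi|_{\mathcal U_0}$ with $\tau_{\mathcal C}$.

Let $v=\sum v_iX_i$ be the image under $\Phi$ of the solid torus containing its core. Cutting out a neighborhood of $L$ shows that $f(M,L)$ is $\tau_{\mathcal C}$ of $M$ with $L$ colored by $v$. Moreover, a linear relation in a solid torus that $f$ always satisfies holds in $\mathcal U$, and therefore holds for $v$. In particular, (a) gives $v^2=v$.

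Let $S$ be the unnormalized $S$-matrix. The maps $\chi_j(X_i)=S_{ij}/d_j$ are characters of the Grothendieck ring. The solid torus surgered along its core, with $v$ on the meridian, gives the vector

$$u=d^{-1}\sum_id_i\chi_i(v)X_i.$$

Condition (b) says $u^2=cu$. Since $(S^2)_{ij}=d^2\delta_{i,j^*}$, we have $\chi_j(u)=d\,v_{j^*}/d_j$. Hence each $v_j/d_j$ is $0$ or $c/d$.

The coefficient of the unit in $v$ is $\delta\neq0$. By $v^2=v$ and positivity, the support of $v$ is closed under taking summands of tensor products. So it spans a fusion subcategory $\mathcal B$, and $v=\delta\,\Omega_{\mathcal B}$. The equation $v^2=v$ now gives $\dim\mathcal B=1/\delta$.

Finally, independence of framings gives $\theta v=v$, so the twist $\theta$ is trivial on $\mathcal B$. $\square$

## 5. Spin Gauge Theories in Dimension Three

Here we realize the partition function of every 3-dimensional finite spin gauge theory by a modular category. Constructions of this kind appear in the physics literature [BGK]. We give a proof of the statement we need.

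Let $R(M,s)\in\mathbb Z/16$ be the Rokhlin invariant, and let $\mathcal I$ be the unitary modular category $SU(2)_2$. By [KM, Theorem 7.1], the invariant of $\mathcal I$ is $\int_s\zeta^{R(M,s)}$ for a primitive 16th root of unity $\zeta$. Thus $\mathcal I\boxtimes\mathcal I^{\mathrm{rev}}$, which is anomaly-free, has invariant

$$\int_{s_2,s_3}\zeta^{R(M,s_2)-R(M,s_3)}.$$

The integrand is unchanged by bordisms over which both spin structures extend.

**Proposition 5.1.** *Let $Q$ be a finite group and $\alpha$ a character of $\Omega_3^{\mathrm{Spin}}(BQ)$. There is an anomaly-free unitary modular category $\mathcal C$ such that*

$$\tau_{\mathcal C}(M)=Z_\alpha(M):=\int_{s,\rho}\alpha(M,s,\rho).$$

*Proof.* The Atiyah-Hirzebruch filtration is $F_1\subset F_2\subset F_3=\Omega_3^{\mathrm{Spin}}(BQ)$. The groups $F_1$ and $F_2/F_1$ are quotients of $H_1(Q;\mathbb Z/2)$ and $H_2(Q;\mathbb Z/2)$, and $F_3/F_2\subset H_3(Q;\mathbb Z)$.

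*Step 1: removing $F_1$.* The group $F_1$ consists of the classes $T^2\times S^1$, with the Lie spin structure on $T^2$ and a holonomy $q$ along $S^1$. On these classes $\alpha=(-1)^{\mu(q)}$ for a homomorphism $\mu:Q\to\mathbb Z/2$. The Rokhlin invariant of $T^3$ is $8$ for the Lie spin structure and $0$ for the others. Hence the character

$$\alpha_0(M,s,\rho)=\alpha(M,s,\rho)\,\zeta^{R(M,s)-R(M,s+\rho^*\mu)}$$

is trivial on $F_1$. On $F_2/F_1$ it is given by a class $n\in H^2(Q;\mathbb Z/2)$.

*Step 2: realizing $\alpha_0$.* We claim that for $x\in H^1(M;\mathbb Z/2)$,

$$\alpha_0(M,s+x,\rho)=(-1)^{\langle x\cup\rho^*n,[M]\rangle}\alpha_0(M,s,\rho).\tag{5.1}$$

The difference $[M,s+x]-[M,s]\in\Omega_3^{\mathrm{Spin}}(M)$ lies in the second filtration step. By naturality, it suffices to show that its image in $H_2(M;\mathbb Z/2)$ is dual to $x$.

Every class in $H^2(M;\mathbb Z/2)$ is pulled back along a map $M\to S^2$. The pairing of our difference with such a class is the change in the spin bordism class of a regular fiber. This change is the value of $x$ on the fiber, which proves (5.1).

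Let $\widetilde Q\to Q$ be the central $\mathbb Z/2$-extension with class $n$. The pullback of $\alpha_0$ to $\widetilde Q$ is trivial on $F_2$. So it is given by a class $\nu\in H^3(\widetilde Q;U(1))$. For fixed $\rho$,

$$\int_s\alpha_0(M,s,\rho)=\int_{\text{lifts }\tilde\rho\text{ of }\rho}\langle\tilde\rho^*\nu,[M]\rangle.$$

Indeed, both sides vanish if $\rho^*n\ne0$, the left side by (5.1). Otherwise both integrands are the same constant, and both groupoids have volume $|H^1(M;\mathbb Z/2)|/|H^0(M;\mathbb Z/2)|$.

So $Z_{\alpha_0}$ is the Dijkgraaf-Witten invariant of $(\widetilde Q,\nu)$, that is, the Turaev-Viro invariant of $\mathrm{Vec}_{\widetilde Q}^\nu$. By [TV], it is the Reshetikhin-Turaev invariant of the Drinfeld center $\mathcal Z$ of this category. The category $\mathcal Z$ is unitary and anomaly-free.

*Step 3: matching the spin structures.* The category $\mathcal C_0=\mathcal Z\boxtimes\mathcal I\boxtimes\mathcal I^{\mathrm{rev}}$ has invariant

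$$\tau_{\mathcal C_0}(M)=\int_{\rho,s_1,s_2,s_3}\alpha_0(M,s_1,\rho)\,\zeta^{R(M,s_2)-R(M,s_3)}.$$

Put $\varepsilon=(s_2-s_1-\rho^*\mu,\ s_3-s_1)\in H^1(M;(\mathbb Z/2)^2)$. Let $f(M,L)$ be the same integral, restricted to the fields for which $\varepsilon$ vanishes on every component of $L$. This link function is positive by Lemma 4.2. It does not depend on framings, and it clearly satisfies (a).

For (b), slide $K'$ over $K$ to get $M_{K\cup K'}\cong M_K\#(S^1\times S^2)$. In first homology, $m$ and $m'$ generate the same subgroup as the meridian in $M_K$ and the new circle. Every field on $S^1\times S^2$ extends over $S^1\times B^3$, so it has weight $1$. Of the $8|Q|$ holonomies along the new circle, one quarter satisfy $\varepsilon=0$. So (b) holds with $c=2|Q|$, and the same count gives $\delta=1/4$.

Proposition 4.3 gives a subcategory $\mathcal T\subset\mathcal C_0$ of dimension 4 with trivial twist. By the balancing identity, $\mathcal T$ is symmetric. By the double centralizer theorem [Mü2], $\mathcal T'$ has Müger center $\mathcal T$ and dimension $d_0^2/4$, where $d_0^2=\dim\mathcal C_0$.

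By [Bru], [Mü1], $\mathcal T'$ has a unitary modularization $\mathcal C$. Its dimension is $d^2$ with $d=d_0/4$, and the modularization functor sends $\Omega_{\mathcal T'}$ to $4\Omega_{\mathcal C}$.

Let $L\subset S^3$, and let $\mathbf m$ be the link of its meridians. By the killing lemma, a meridian colored by $\Omega_{\mathcal T}/4$ turns $\Omega_{\mathcal C_0}$ into $\Omega_{\mathcal T'}$. So

$$4^{|L|}\,\mathrm{ev}(\Omega_{\mathcal C}L)=\mathrm{ev}(\Omega_{\mathcal T'}L)=d_0^{|L|+1}f(S^3_L,\mathbf m).$$

The meridians generate $H_1(S^3_L)$, so they impose $\varepsilon=0$ globally. The integrand then becomes $\alpha(M,s_1,\rho)$. The automorphisms of $s_2$ and $s_3$ contribute a factor $1/4$. Therefore

$$\mathrm{ev}(\Omega_{\mathcal C}L)=d^{|L|+1}Z_\alpha(S^3_L).$$

Taking $L$ empty gives $Z_\alpha(S^3)=1/d$. Taking $L$ to be a $\pm1$-framed unknot then shows that $\mathcal C$ is anomaly-free. The formula now says that $\tau_{\mathcal C}=Z_\alpha$. $\square$

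## 6. Realizing Gauge Theories by Premodular Categories

We now prove Theorem B. The idea is to give the gauge theory a boundary condition by enlarging the group on the boundary. This is the symmetry extension method of [WWW]; see [KOT] for fermionic versions. Our category will be found inside the modular category that describes the theory on $M\times I$.

**Lemma 6.1.** *For every finite group $G$ there is a finite group $P$ and a surjection $P\to G$ such that the image of $\Omega_4^{\mathrm{Spin}}(BP)$ in $\Omega_4^{\mathrm{Spin}}(BG)$ is generated by $K3$.*

*Proof.* Map a finitely generated free profinite group onto $G$. It has cohomological dimension at most one, and its cohomology is the colimit of that of its finite quotients. So the finite groups $H^4(G;\mathbb Q/\mathbb Z)$, $H^3(G;\mathbb Z/2)$ and $H^2(G;\mathbb Z/2)$ die in some finite quotient $P_1$ lying over $G$.

Dually, $P_1\to G$ induces zero on $H_4(-;\mathbb Z)$, $H_3(-;\mathbb Z/2)$ and $H_2(-;\mathbb Z/2)$. It therefore maps the filtration step $F_p$ of $\Omega_4^{\mathrm{Spin}}$ into $F_{p-1}$ for $p=4,3,2$. Repeat the construction to get $P_3\to P_2\to P_1\to G$. The composite lands in $F_1$. Since $\Omega_3^{\mathrm{Spin}}=0$, we have $F_1=F_0=\Omega_4^{\mathrm{Spin}}$. $\square$

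*Proof of Theorem B.*

*Step 1: reduction to $\beta(K3)=1$.* The unitary modular category $SU(2)_{12n-2}$ has central charge $3-\frac1{2n}$, so $\kappa^{-16}=e^{2\pi i/n}$. Hence some product $\mathcal M$ of such categories has $\kappa_{\mathcal M}^{\sigma(K3)}=\beta(K3)$. The invariant $Z_{CY}$ is multiplicative under Deligne products. By (1.1), it suffices to realize $\beta\kappa_{\mathcal M}^{-\sigma}$. So we assume $\beta(K3)=1$.

*Step 2: the boundary condition.* Take $P$ from Lemma 6.1. Let $\mathbf H=(H,t')$, where $H=P\times\langle t'\rangle$ and $t'$ has order two. Extend $P\to G$ to $H$ by sending $t'$ to $t$, and put $k=|\ker(H\to G)|$. Then $\beta$ is trivial on the image of $\Omega_4^{\mathbf H}=\Omega_4^{\mathrm{Spin}}(BP)$.

A *field* on a 4-manifold $X$ will be a $\mathbf G$-structure on $X$ together with a lift to an $\mathbf H$-structure on $\partial X$. Bordism classes of manifolds with fields form the relative group in the exact sequence

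$$\Omega_4^{\mathbf H}\to\Omega_4^{\mathbf G}\to\Omega_4(\mathbf G,\mathbf H).$$

Since $U(1)$ is divisible, $\beta$ is the pullback of a character $\tilde\beta:\Omega_4(\mathbf G,\mathbf H)\to U(1)$. Write $\widetilde Z(X)=\int\tilde\beta$, integrating over all fields on $X$.

We record two properties.

1. Removing from the interior of $X$ a codimension-zero submanifold over which the structure lifts to $\mathbf H$ does not change the relative bordism class. The bordism is $X\times I$.
2. We have $\widetilde Z(X\natural(S^2\times B^2))=k\,\widetilde Z(X)$.

For the second property, note that the $\mathbf G$-structures are unchanged, while the new circle in the boundary admits $k$ lifts. The weight is unchanged too. Indeed, every field on $S^2\times B^2$ is null-bordant through $B^3\times B^2$, with the lift extended over $B^3\times S^1$.

*Step 3: a modular category.* A field on $M\times I$ consists of two $\mathbf H$-structures on $M$ and an isomorphism between the induced $\mathbf G$-structures. This is a structure for the pair

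$$(H\times_GH,\ (t',t')).$$

That group is $Q\times\langle(t',t')\rangle$, where $Q$ consists of the elements whose first coordinate lies in $P$. Moreover, $\alpha(M)=\tilde\beta(M\times I)$ is a character of $\Omega_3^{\mathrm{Spin}}(BQ)$.

By Proposition 5.1, there is an anomaly-free unitary modular category $\mathcal C$ with $\tau_{\mathcal C}(M)=\widetilde Z(M\times I)$. Taking $M=S^3$ gives $d=(\dim\mathcal C)^{1/2}=|H\times_GH|=k|H|$.

*Step 4: the subcategory.* Let $X(M,L)$ be $M\times I$ with 2-handles attached along $L\times\{1\}$. Put

$$f(M,L)=k^{-|L|}\,\widetilde Z(X(M,L)).$$

Cutting $M$ along $\Sigma$ cuts $X(M,L)$ along $\Sigma\times I$. Fields glue along this piece, and $\tilde\beta$ is a bordism character. So $f$ is positive by Lemma 4.2. We check the other hypotheses of Proposition 4.3.

(a) Sliding the handle of $K'$ over that of $K$ splits off a boundary summand $S^2\times B^2$. By property (2), this contributes $k$, which cancels the extra factor $k^{-1}$.

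(b) The handle along $m$ is dual to the surgery on $K$. So $X(M_K,L\cup m)$ is $M\times I$ with 2-handles along $L\times\{1\}$ and along $K\times\{0\}$. The argument for (a), applied at the lower end, gives (b) with $c=1$.

(c) The manifold $X(S^1\times S^2,S^1\times\mathrm{pt})$ is $S^2\times B^2$ with an open ball removed. All fields on it have weight $1$. The $\mathbf G$-structures have volume $1/|G|$. The lifts on $S^3$ and on $S^1\times S^2$ have volumes $1/k$ and $1$. Hence $\delta=1/(k^2|G|)=1/(k|H|)$.

We obtain a unitary premodular category $\mathcal A\subset\mathcal C$, of dimension $\mathcal D=k|H|=d$, such that

$$\tau_{\mathcal C}(M;\Omega_{\mathcal A}L)=(\mathcal D/k)^{|L|}\,\widetilde Z(X(M,L)).\tag{6.1}$$

*Step 5: the invariant of $\mathcal A$.* Let $W$ be closed and connected, with one 0-handle and one 4-handle. Let $N,M,L$ be as in §2.2, and let $N^*$ be the union of the 3- and 4-handles. Then $W=N\cup X(M,L)\cup N^*$.

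Structures on $\partial N$ and $\partial N^*$ extend uniquely over $N$ and $N^*$. So $\mathbf G$-structures on $X(M,L)$ are the same as those on $W$. For each such $\varphi$, the lifts on the two boundary components have volumes $k^{n_1-1}$ and $k^{n_3-1}$. By property (1), each resulting field has weight $\beta(W,\varphi)$. Thus

$$\widetilde Z(X(M,L))=k^{n_1+n_3-2}\,Z_{\mathbf G,\beta}(W).$$

The killing lemma in the modular category $\mathcal C$ gives $\tau_{\mathcal C}(M;\Gamma)=d^{\,n_1-1}\langle\Gamma\rangle$. Combining this with (2.1) and (6.1),

$$Z_{CY}(W)=\mathcal D^{1-n_3}\,\mathcal D^{1-n_1}(\mathcal D/k)^{n_2}\,k^{n_1+n_3-2}\,Z_{\mathbf G,\beta}(W)=|H|^{\chi(W)}Z_{\mathbf G,\beta}(W).\qquad\square$$

## 7. What $Z_{CY}$ Detects

In this section we apply Theorems A and B to 4-manifold topology. The counting argument below is modeled on [RS], which treats the case of finite fundamental groups for gauge theories. We write $\hat\pi^+(W)$ for the profinite completion of $\pi^+(W)$.

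**Theorem 7.1.** *For closed connected 4-manifolds $W$ and $W'$, the following are equivalent.*

1. *$Z_{CY}(W)=Z_{CY}(W')$ for every premodular category.*
2. *$Z_{CY}(W)=Z_{CY}(W')$ for every unitary premodular category.*
3. *$\chi(W)=\chi(W')$, and there is an isomorphism $h:\hat\pi^+(W)\to\hat\pi^+(W')$ with $h(t_W)=t_{W'}$ such that*

   $$[W,\varphi\circ h]=[W',\varphi]\in\Omega_4^{\mathbf G}$$

   *for every pair $\mathbf G$ and every $\varphi\in\mathrm{Hom}(W',\mathbf G)$.*

*If both fundamental groups are finite, these conditions are also equivalent to the following.*

4. *$\chi(W)=\chi(W')$, and $W\#^r(S^2\times S^2)$ is orientation-preservingly diffeomorphic to $W'\#^r(S^2\times S^2)$ for some $r$.*

*Proof.* Theorem A shows that (3) implies (1), and (1) clearly implies (2).

Assume (2). Taking absolute values in (1.1) gives $\chi(W)=\chi(W')$. By Theorem B, $Z_{\mathbf G,\beta}(W)=Z_{\mathbf G,\beta}(W')$ for every pair and every finite-order $\beta$.

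A finite subset of the finitely generated abelian group $\Omega_4^{\mathbf G}$ injects into some finite quotient. By Fourier inversion in that quotient, the multiset

$$\{[W,\varphi]:\varphi\in\mathrm{Hom}(W,\mathbf G)\}$$

agrees with the corresponding multiset for $W'$. Sorting homomorphisms by their images and inducting on $|G|$, the same holds with only surjective $\varphi$.

Let $Q_n(W)$ be the quotient of $\pi^+(W)$ by the intersection of all its subgroups of index at most $n$. This is a finite group, and the image of $t_W$ makes it a pair. By the previous paragraph, there is a surjection of pairs $\pi^+(W')\to Q_n(W)$ with the same bordism class as the quotient map of $W$. It factors through $Q_n(W')$. By symmetry the two finite groups have the same order, so the induced map is an isomorphism.

Thus the isomorphisms of pairs $Q_n(W)\to Q_n(W')$ that match the bordism classes form a nonempty finite set. These sets form an inverse system in $n$. Any element of the inverse limit is an $h$ as in (3).

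Now suppose the fundamental groups are finite, and let $\mathbf G=(\pi^+(W),t_W)$. The tautological structure gives a map

$$W\to B\big((\mathrm{Spin}\times G)/\langle(-1,t)\rangle\big).$$

It is 2-connected, because on fibers over $BSO$ it is the map $\mathrm{Fr}(W)\to BG$. Passing from tangent to normal bundles, it is therefore a normal 1-smoothing.

So (3) says that $W$ and $W'$ have the same Euler characteristic and admit bordant normal 1-smoothings in the same normal 1-type. By Kreck's theorem [Kr, Theorem C], this is equivalent to (4). $\square$

**Corollary 7.2.** *There is a unitary premodular category whose Crane-Yetter invariant distinguishes two closed 4-manifolds that are orientation-preservingly homotopy equivalent.*

*Proof.* Teichner [Te, Example 5.2.4] constructs homotopy equivalent closed oriented 4-manifolds, with finite fundamental group, that are not stably diffeomorphic. Apply Theorem 7.1. $\square$

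If a category is modularizable, the invariant of its Müger center $\mathrm{Rep}(G)$ is $|G|^{\chi-1}|\mathrm{Hom}(\pi_1,G)|$, and that of its modularization is given by (1.1). So the conjecture of [BB] would imply that $Z_{CY}$ depends only on $\pi_1$, $\chi$ and $\sigma$.

**Corollary 7.3.** *There is a modularizable unitary premodular category whose Crane-Yetter invariant is not determined by $\pi_1$, $\chi$ and $\sigma$. In particular, [BB, Conjecture 8.1] is false.*

*Proof.* Let $G=(\mathbb Z/2)^2$ and $t=1$. The map $\Omega_4^{SO}(BG)\to H_4(G;\mathbb Z)=(\mathbb Z/2)^2$ is onto. Let $\beta$ be a nontrivial character pulled back along it, and let $\mathcal A$ be given by Theorem B.

We have $Z_{CY}(\mathbb{CP}^2)\neq0$. By Theorem A, $\mathbb{CP}^2$ admits a structure for the pair of $\mathcal A$. Since $\pi^+(\mathbb{CP}^2)$ is trivial, the twist on the Müger center of $\mathcal A$ is trivial. As $\mathcal A$ is unitary, it is modularizable.

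Choose a connected $(W,\varphi)$ with $\beta(W,\varphi)\ne1$. Let $W'$ be the boundary of a regular neighborhood in $\mathbb R^5$ of a presentation complex for $\pi_1W$. Every $G$-bundle on $W'$ extends over this neighborhood. Therefore

$$\mathrm{Re}\,Z_{\mathbf G,\beta}(W)<\frac{|\mathrm{Hom}(\pi_1W,G)|}{|G|}=Z_{\mathbf G,\beta}(W').$$

Connected sums with $\pm\mathbb{CP}^2$ change neither side. Using them, we can make the Euler characteristics and signatures of $W$ and $W'$ agree. $\square$

## References

[At] M. F. Atiyah, *The signature of fibre-bundles*, in Global Analysis, Univ. Tokyo Press, 1969.

[BB] M. Bärenz, J. W. Barrett, *Dichromatic state sum models for four-manifolds from pivotal functors*, arXiv:1601.03580.

[BGK] L. Bhardwaj, D. Gaiotto, A. Kapustin, *State sum constructions of spin-TFTs and string net constructions of fermionic phases of matter*, JHEP (2017).

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

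[Bi] D. Bisch, *A note on intermediate subfactors*, Pacific J. Math. 163 (1994).

[Br] L. H. Brewis, *Torsion, quadratic refinements and covers in four-dimensional gauge theory II*, arXiv:2612.04424.

[Bru] A. Bruguières, *Catégories prémodulaires, modularisations et invariants des variétés de dimension 3*, Math. Ann. 316 (2000).

[BuB] D. Bulmash, M. Barkeshli, *Absolute anomalies in (2+1)D symmetry-enriched topological phases and exact (3+1)D constructions*, Phys. Rev. Research 2 (2020).

[CKY] L. Crane, L. Kauffman, D. Yetter, *State-sum invariants of 4-manifolds*, J. Knot Theory Ramifications 6 (1997).

[CY] L. Crane, D. Yetter, *A categorical construction of 4D topological quantum field theories*, in Quantum Topology, World Scientific, 1993.

[De1] P. Deligne, *Catégories tannakiennes*, in The Grothendieck Festschrift II, Birkhäuser, 1990.

[De2] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).

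[DM] P. Deligne, J. Milne, *Tannakian categories*, in Lecture Notes in Math. 900, Springer, 1982.

[DYY] A. Debray, W. Ye, M. Yu, *Bosonization and anomaly indicators of (2+1)-D fermionic topological orders*, arXiv:2312.13341.

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[JF] T. Johnson-Freyd, *On the classification of topological orders*, Comm. Math. Phys. 393 (2022).

[KM] R. Kirby, P. Melvin, *The 3-manifold invariants of Witten and Reshetikhin-Turaev for sl(2,C)*, Invent. Math. 105 (1991).

[KOT] R. Kobayashi, K. Ohmori, Y. Tachikawa, *On gapped boundaries for SPT phases beyond group cohomology*, arXiv:1905.05391.

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Mü1] M. Müger, *Galois theory for braided tensor categories and the modular closure*, Adv. Math. 150 (2000).

[Mü2] M. Müger, *On the structure of modular categories*, Proc. London Math. Soc. 87 (2003).

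[MW] J. McNamara, Z. Wang, *Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories*, arXiv:2607.01322.

[Re] D. Reutter, *Semisimple 4-dimensional topological field theories cannot detect exotic smooth structure*, arXiv:2001.02288.

[Ro] J. Roberts, *Skein theory and Turaev-Viro invariants*, Topology 34 (1995).

[RS] D. Reutter, C. Schommer-Pries, *Semisimple field theories detect stable diffeomorphism*, arXiv:2206.10031.

[Te] P. Teichner, *Topological four-manifolds with finite fundamental group*, thesis, Mainz, 1992.

[Th] Y. H. Tham, *On the category of boundary values in the extended Crane-Yetter TQFT*, arXiv:2108.13467.

[TKBB] S. Tata, R. Kobayashi, D. Bulmash, M. Barkeshli, *Anomalies in (2+1)D fermionic topological phases and (3+1)D path integral state sums for fermionic SPTs*, arXiv:2104.14567.

[Tu] V. Turaev, *Quantum Invariants of Knots and 3-Manifolds*, de Gruyter, 1994.

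[TV] V. Turaev, A. Virelizier, *Monoidal Categories and Topological Field Theory*, Birkhäuser, 2017.

[Va] C. Vafa, *Toward classification of conformal theories*, Phys. Lett. B 206 (1988).

[WWW] J. Wang, X.-G. Wen, E. Witten, *Symmetric gapped interfaces of SPT and SET states: systematic constructions*, Phys. Rev. X 8 (2018).

[YZ] W. Ye, L. Zou, *Anomaly of (2+1)-dimensional symmetry-enriched topological order from (3+1)-dimensional topological quantum field theory*, arXiv:2210.02444.
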